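\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}

\title{On the number of components of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

The representations of the fundamental group of a projective manifold in a
reductive group form an affine scheme.
We determine how many irreducible components it can have.
For a fixed group and a fixed dimension, the number is at most exponential in
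the canonical volume of a minimal manifold of general type.
This order of growth is attained for $GL_r$ in every dimension at least $2$.
We formulate the problem and recall earlier work in \S1.
We bound the curvature of Hodge bundles in \S2, and deduce in \S3 that all
flat bundles of a given rank become globally generated after a uniform twist.
In \S4, we parametrize flat bundles by equations of bounded degree in a number
of unknowns which is linear in the volume.
The bound follows in \S5 (Theorem~\ref{main}).
It applies in particular to the number of rigid local systems.

The base field is $\C$.
Throughout, $X$ is a smooth connected projective variety of dimension
$n \ge 1$ with a base point $o$.
Algebraic and holomorphic vector bundles on $X$ are identified.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Representation schemes}

\begin{Defn}
The {\it multiplicity} of an irreducible component of a scheme of finite type
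is the length of the local ring at its generic point.
We write $\nu(Z)$ for the sum of the multiplicities of the irreducible
components of $Z$.
For a reductive group $G$, we set
\[
R(X,G) = \operatorname{Hom}(\pi_1(X,o),G), \qquad \nu(X,G) = \nu(R(X,G)).
\]
\end{Defn}

The character variety is a quotient of $R(X,G)$, so it has at most $\nu(X,G)$
irreducible components.
The problem is to find the growth of $\nu(X,G)$ in terms of the numerical
invariants of $X$.

The number $\nu(X,GL_1)$ is the order of the torsion subgroup of the
N\'eron--Severi group.
It was first bounded explicitly by Kweon \cite{Kweon}, and more recently by
Gu \cite{Gu}.
Torsion in higher cohomology is treated by Kweon and Venkatesh \cite{KV}.
We are concerned with non-abelian groups.
For these, a presentation of $\pi_1(X)$ of total length $\ell$ gives
$\log \nu(X,G) = O(\ell)$ by B\'ezout's theorem.
But semialgebraic triangulation bounds $\ell$ only by a large power of the
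degree of $X$.
We shall use connections instead of presentations, and measure the size of $X$
by the following divisors.

\begin{Defn}\label{admissible}
A divisor $A$ on $X$ is {\it admissible} if it satisfies three conditions:

(1) $\vert A \vert$ is free and $A^n > 0$.

(2) $A - K_X$ is nef.

(3) The morphism $\phi: X \to Y$ with connected fibers defined by the
multiples of $A$ induces an isomorphism of fundamental groups.
\end{Defn}

\begin{Prop}\label{examples}
(1) If $H$ is very ample, then $K_X + (n+2)H$ is admissible.

(2) If $K_X$ is nef and big, then $aK_X$ is admissible for
$a = 2(n+2)!(n+2)$.
\end{Prop}

\begin{proof}
(1) By the Kodaira vanishing theorem and Castelnuovo--Mumford regularity,
$K_X + (n+1)H$ is free.
Hence $K_X+(n+2)H$ is very ample.

(2) The freeness is Theorem~1.1 of \cite{Kollar-free}.
The variety $Y$ is the canonical model of $X$, and $\phi$ is a resolution of
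its canonical singularities.
A resolution of log terminal singularities does not change the fundamental
group \cite{Takayama}.
\end{proof}

\begin{Lem}\label{sections}
Let $A$ be a free divisor with $A^n>0$, and let $k \ge 0$ be an integer.

(1) If $L \cdot A^{n-1} \le kA^n$, then $h^0(X,L) \le (k+1)^n A^n$.

(2) If $A$ is admissible, then
$h^0(X,\Omega^1_X(kA)) \le n(k+n+2)^n A^n$.
\end{Lem}

\begin{proof}
(1) For $n=1$, we have $h^0(L) \le k \deg A + 1$.
For $n \ge 2$, a general member $S \in \vert A \vert$ is smooth and connected.
The divisor $L-(k+1)A$ has negative intersection with $A^{n-1}$, so it has no
sections.
Therefore
\[
h^0(X,L) \le \sum_{j=0}^k h^0(S,(L-jA)\vert_S),
\]
and we conclude by induction.

(2) Choose $n+1$ sections of $A$ without common zeros.
They define a generically finite morphism $X \to \mathbb{P}^n$.
The bundle $\Omega^{n-1}_{\mathbb{P}^n}(n)$ has $n$ sections which are
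independent at a general point.
The exterior products with their pull-backs give an injection
\[
\Omega^1_X(kA) \to \cO_X(K_X+(k+n)A)^{\oplus n}.
\]
Since $K_X \cdot A^{n-1} \le A^n$, we can apply (1).
\end{proof}

We shall count components by the following standard form of B\'ezout's
theorem.
Its use for parameter spaces is familiar from the case of Chow varieties
(cf. \cite{Kollar-book}~I.3.28).

\begin{Lem}\label{Bezout}
Let $Z$ be an open subscheme of a closed subscheme of $\mathbb{A}^D$ defined
by polynomials of degree at most $d$, where $d \ge 2$.
Then $\nu(Z) \le 2d^D$.
\end{Lem}

\begin{proof}
Let $W_1, \dots, W_s$ be the components of codimension $c$.
By prime avoidance, $c$ general linear combinations $g_1, \dots, g_c$ of the
equations form a system of parameters in each regular local ring
$\cO_{\mathbb{A}^D,W_i}$.
The multiplicity of $W_i$ in $Z$ is at most the colength of
$(g_1, \dots, g_c)$ in this ring.
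This colength is the intersection multiplicity of the $g_j$ along $W_i$.
The sum of these intersection multiplicities is at most $d^c$
(\cite{Fulton}~\S12.3).
Finally $\sum_{c=0}^D d^c \le 2d^D$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Curvature of Hodge bundles}

The estimate in this section is a form of the Schwarz lemma for variations of
Hodge structure (\cite{GS}, \cite{Yau-Schwarz}), which also underlies the
Arakelov inequalities (e.g. \cite{JZ}).
We include the proof because we need a constant that does not depend on $X$.
Stability refers to slopes with respect to a fixed ample divisor $H$.

\begin{Defn}
A {\it Hodge bundle} is a stable Higgs bundle $(E,\theta)$ with vanishing
rational Chern classes, together with a decomposition $E = \bigoplus_p E^p$
such that $\theta(E^p) \subset E^{p-1} \otimes \Omega^1_X$.
\end{Defn}

Assume that $E$ has rank at most $r$.
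By stability, the indices $p$ which occur are consecutive.
We shift them so that $0 \le p \le r-1$.
Let $\Gamma$ be the endomorphism which acts by $p$ on $E^p$, and set
\[
\lambda = \bigotimes_p (\det E^p)^{\otimes p}.
\]

Write $\theta = \sum \theta_\alpha dz_\alpha$ in local coordinates.
By Simpson (\cite{Simpson-Higgs}, Theorem~1 and \S4), $E$ has a hermitian
metric for which the $E^p$ are orthogonal and whose curvature
$F = \sum F_{\alpha\bar\beta}\, dz_\alpha \wedge d\bar z_\beta$ satisfies
\begin{equation}\label{Hitchin}
F_{\alpha\bar\beta} = -[\theta_\alpha,\theta_\beta^*].
\end{equation}
Since $[\Gamma,\theta_\alpha] = -\theta_\alpha$, we have
\begin{equation}\label{trace}
\tr(\Gamma F_{\alpha\bar\beta}) = \tr(\theta_\alpha\theta_\beta^*).
\end{equation}
Thus the curvature form of $\lambda$, which represents $2\pi c_1(\lambda)$,
is the semipositive form
\[
\eta = \sqrt{-1} \sum \tr(\theta_\alpha\theta_\beta^*)\,
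dz_\alpha \wedge d\bar z_\beta .
\]
Endomorphisms are measured by the Hilbert--Schmidt norm, so that
$\vert \Gamma \vert^2 \le r^3$.

\begin{Lem}\label{Schwarz}
If $\omega$ is a K\"ahler form with
$\operatorname{Ric}(\omega) \ge -\omega$, then $\eta \le r^3\omega$.
\end{Lem}

\begin{proof}
Let $u = \vert\theta\vert^2$, which is the trace of $\eta$ with respect to
$\omega$.
It is enough to prove $u \le r^3$.
We take normal coordinates at a point where $u$ is maximal, and put
$M = \sum_\alpha [\theta_\alpha,\theta_\alpha^*]$.

We apply the Bochner formula to the holomorphic section $\theta$ of
$\Omega^1_X \otimes \operatorname{End} E$.
The curvature of $\Omega^1_X$ contributes at least $-u$.
By (\ref{Hitchin}), that of $\operatorname{End} E$ contributes
\[
\sum_\beta \tr([M,\theta_\beta]\theta_\beta^*)
= \sum_\beta \tr(M[\theta_\beta,\theta_\beta^*]) = \vert M \vert^2 .
\]
Hence
\[
0 \ge \sum_\alpha \partial_\alpha\bar\partial_\alpha u
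\ge \vert M \vert^2 - u.
\]
On the other hand, $u = -\tr(\Gamma M)$ by (\ref{trace}).
Therefore $u^2 \le r^3\vert M \vert^2 \le r^3 u$.
\end{proof}

\begin{Prop}\label{positivity}
Let $(E,\theta)$ be a Hodge bundle of rank at most $r$.

(1) $E \otimes \lambda^{\otimes n}$ is Nakano semipositive.

(2) If $A$ is admissible, then $r^3A - \lambda$ is nef.
\end{Prop}

\begin{proof}
(1) We choose coordinates in which $\eta$ is diagonal at a given point.
For vectors $v_1, \dots, v_n$ in the fiber of $E$, (\ref{Hitchin}) gives
\[
\begin{split}
\sum_{\alpha,\beta} \langle F_{\alpha\bar\beta}v_\alpha,v_\beta\rangle
&= \Big\vert \sum_\alpha \theta_\alpha v_\alpha \Big\vert^2
- \sum_{\alpha,\beta}
\langle \theta_\beta^* v_\alpha, \theta_\alpha^* v_\beta \rangle \\
&\ge -\Big(\sum_\alpha \vert\theta_\alpha\vert \vert v_\alpha\vert\Big)^2
\ge -n\sum_\alpha \vert\theta_\alpha\vert^2 \vert v_\alpha\vert^2 .
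\end{split}
\]
The curvature of $\lambda^{\otimes n}$ adds
$n\sum_\alpha \vert\theta_\alpha\vert^2 \vert v_\alpha\vert^2$.

(2) For $\epsilon > 0$, both $A+\epsilon H$ and $A+\epsilon H - K_X$ are
K\"ahler classes.
Choose a K\"ahler form $\chi$ in $2\pi c_1(A+\epsilon H-K_X)$.
By the theorem of Aubin and Yau (\cite{Aubin}, \cite{Yau}), there is a
K\"ahler form $\omega$ in $2\pi c_1(A+\epsilon H)$ with
$\operatorname{Ric}(\omega) = -\omega+\chi$.
By Lemma~\ref{Schwarz}, $r^3(A+\epsilon H)-\lambda$ is represented by a
semipositive form.
We let $\epsilon$ tend to $0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Global generation of flat bundles}

Simpson \cite{Simpson-moduli} proved that the flat bundles of a given rank on
$X$ form a bounded family.
We need an explicit version of this fact.
The curvature of a harmonic metric is not bounded as the flat bundle varies,
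so we first pass to Hodge bundles.

\begin{Prop}\label{filtration}
A flat bundle $(V,\nabla)$ of rank $r$ on $X$ has a finite filtration by
coherent subsheaves such that $\operatorname{Gr} V$ is a successive extension
of Hodge bundles of rank at most $r$.
\end{Prop}

\begin{proof}
Every subsheaf preserved by $\nabla$ has degree $0$, so $(V,\nabla)$ is
semistable.
A semistable flat bundle has a Griffiths transverse filtration whose graded
Higgs sheaf $(\operatorname{Gr} V,\theta)$ is torsion free and semistable.
This is due to Simpson \cite{Simpson-iterated} for curves, and is Theorem~A.4
of \cite{LSZ} and Theorem~5.5 of \cite{Langer} in general.

The sheaf $\operatorname{Gr} V$ has vanishing rational Chern classes and the
Hilbert polynomial of a trivial bundle.
By Theorem~2 of \cite{Simpson-Higgs}, such a semistable Higgs sheaf is a
successive extension of stable Higgs bundles with vanishing Chern classes.

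Choose $t \in \C^*$ which is not a root of unity.
The grading gives
$(\operatorname{Gr} V,\theta) \cong (\operatorname{Gr} V,t\theta)$.
Thus multiplication of the Higgs field by $t$ permutes the isomorphism classes
of the stable factors, and a power of $t$ fixes all of them.
By Lemma~4.1 of \cite{Simpson-Higgs}, a Higgs bundle fixed by a scalar of
infinite order is a system of Hodge bundles.
\end{proof}

We use the following form of the Kawamata--Viehweg vanishing theorem:
if $E_0$ is Nakano semipositive and $L$ is nef and big, then
\begin{equation}\label{KV}
H^i(X,K_X \otimes E_0 \otimes L) = 0 \qquad (i>0).
\end{equation}
It follows from the $L^2$ estimate of \cite{Demailly}, Th\'eor\`eme~5.1,
because $L$ has a singular metric with strictly positive curvature and trivial
multiplier ideal.

\begin{Thm}\label{generation}
Let $A$ be admissible, and let $V$ be a flat bundle of rank $r$.

(1) $H^i(X,V(kA)) = 0$ for $i>0$ and $k \ge nr^3+2$.

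(2) $V(mA)$ is globally generated for $m = nr^3+n+2$.
\end{Thm}

\begin{proof}
(1) By Proposition~\ref{filtration}, it is enough to prove the vanishing for a
Hodge bundle $E$ of rank at most $r$.
The divisor
\[
L = kA-K_X-n\lambda = (k-1-nr^3)A + (A-K_X) + n(r^3A-\lambda)
\]
is nef and big by Proposition~\ref{positivity}~(2).
We apply (\ref{KV}) to $E_0 = E \otimes \lambda^{\otimes n}$.

(2) Let $k \ge m$.
Then $H^i(X,V((k-i)A)) = 0$ for $1 \le i \le n$.
The Koszul complex of $n+1$ sections of $A$ without common zeros shows that
\[
H^0(X,V(kA)) \otimes H^0(X,A) \to H^0(X,V((k+1)A))
\]
is surjective.
Hence, if the sections of $V(mA)$ fail to generate at some point, then so do
those of $V(kA)$ for all $k \ge m$.
But $V$ is the pull-back of a vector bundle on $Y$ by
Definition~\ref{admissible}~(3), and $A$ is the pull-back of an ample divisor.
Thus $V(kA)$ is globally generated for large $k$.
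\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Equations for flat connections}

The usual parameter space for flat bundles is built from a Quot scheme
\cite{Simpson-moduli}.
It involves a basis of all sections of $V(mA)$, and hence a number of unknowns
which is at least quadratic in $A^n$.
We use only a bounded number of sections of $V(mA)$ and $V^*(mA)$, and record
their pairings and their Wronskians.

We realize $G$ as the subgroup of $GL_r$ which fixes finitely many tensors
\[
w_j \in (\C^r)^{\otimes k_j} \qquad (j = 1, \dots, l).
\]
For $G = GL_r$, we take $l=0$.
In general, we embed $G$ in some $SL_r$.
A reductive subgroup of $GL_r$ is the stabilizer of finitely many mixed tensors
(\cite{Deligne-Hodge}~3.1).
We add the determinant tensor and replace $(\C^r)^*$ by
$\bigwedge^{r-1}\C^r$.

In this section, $A$ is admissible, $m = nr^3+n+2$ and $N = r+n$.
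We fix a trivialization of $\cO_X(A)$ at $o$.

\begin{Defn}\label{rigidified}
A {\it rigidified flat bundle} over a complex space $T$ consists of a vector
bundle $V$ of rank $r$ on $X \times T$, a flat connection $\nabla$ along $X$,
and homomorphisms
\[
\sigma: \cO(-mA)^{\oplus N} \to V, \qquad \tau: V \to \cO(mA)^{\oplus N}
\]
with the following properties:

(1) $\sigma$ is surjective, and $\tau$ is an isomorphism onto a subbundle.

(2) The first $r$ components of $\sigma$ form a frame of $V$ along
$\{o\} \times T$.

(3) The monodromy, written in this frame, takes values in $G$.
\end{Defn}

By the Riemann--Hilbert correspondence with parameters
(\cite{Deligne-ED}~I.2.23), condition (3) means that each $w_j$ extends to a
flat section $\tilde w_j$ of $V^{\otimes k_j}$.
This extension is unique.

Let $e$ be a local generator of $\cO_X(A)$.
It turns $\sigma$ and $\tau$ into maps $\cO^{\oplus N} \to V$ and
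$V \to \cO^{\oplus N}$.
We put
\begin{equation}\label{invariants}
p = \tau\sigma, \qquad b = (\nabla\tau)\sigma - \tau\nabla\sigma, \qquad
f_j = \tau^{\otimes k_j}\tilde w_j .
\end{equation}
Replacing $e$ by $ue$ for a unit $u$ multiplies both $\sigma$ and $\tau$ by
$u^{-m}$.
The terms involving $du$ cancel in $b$.
Therefore $(p,b,f_1, \dots, f_l)$ defines a morphism from $T$ to the vector
space
\[
\mathbb{V} = H^0(X,2mA)^{\oplus N^2} \oplus
H^0(X,\Omega^1_X(2mA))^{\oplus N^2} \oplus
\bigoplus_{j=1}^l H^0(X,k_jmA)^{\oplus N^{k_j}} .
\]

Conversely, let $(p,b,f_1, \dots, f_l)$ be any element of $\mathbb{V}$, written
by means of a local generator $e$.
We set $q = \frac12(dp-b)$.
For subsets $I,J \subset \{1, \dots, N\}$ with $r$ elements, let $p_{IJ}$ be the
submatrix of $p$ with rows in $I$ and columns in $J$.
We define an $N \times N$ matrix of $1$-forms by
\[
\Theta_{IJ} = (dp-q)_J \adj(p_{IJ}) \operatorname{pr}_I .
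\]
Here the subscript $J$ selects the columns in $J$, $\adj$ is the adjugate
matrix, and $\operatorname{pr}_I$ is the projection to the coordinates in $I$.
For a tensor $f \in (\cO^{\oplus N})^{\otimes k}$, let $f_{(a)}$ be the
$N \times N^{k-1}$ matrix whose rows are indexed by the $a$-th factor.
We write $\Theta^{(a)}_{IJ}$ for the action of $\Theta_{IJ}$ on that factor.
Finally, $p_0$ denotes the first $r$ columns of $p$.

\begin{Defn}\label{equations}
Consider the following conditions on an element of $\mathbb{V}$.
The first three are imposed for all local generators $e$, all local vector
fields $\xi$, and all $I,J,j,a$.

(E1) The minors of size $r+1$ vanish for the two matrices
\[
\begin{pmatrix} p & q(\xi) \end{pmatrix}, \qquad
\begin{pmatrix} p \\ (dp-q)(\xi) \end{pmatrix}.
\]

(E2) $\det(p_{IJ})\,dq = \Theta_{IJ} \wedge q$.

(E3) The minors of size $r+1$ of
$\begin{pmatrix} p & (f_j)_{(a)} \end{pmatrix}$ vanish, and
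\[
\det(p_{IJ})\,df_j = \sum_{a=1}^{k_j} \Theta_{IJ}^{(a)} f_j .
\]

(E4) $f_j(o) = p_0(o)^{\otimes k_j}w_j$.

By evaluation at the points of $X$, they define a closed subscheme of
$\mathbb{V}$.
Let $Z$ be its open subscheme where $p$ has rank $r$ at every point of $X$ and
$p_0(o)$ has rank $r$.
\end{Defn}

The value at a point of any derivative of $p$, $b$ or $f_j$ is a linear
function on $\mathbb{V}$.
Thus the equations have degree at most
\begin{equation}\label{degree}
d = \max\{r+1,k_1, \dots, k_l\}.
\end{equation}
Their number is irrelevant for Lemma~\ref{Bezout}.

\begin{Prop}\label{represents}
The formulas (\ref{invariants}) give a bijection between isomorphism classes of
rigidified flat bundles over $T$ and morphisms $T \to Z^{\mathrm{an}}$.
\end{Prop}

\begin{proof}
Suppose first that $V,\sigma,\tau$ satisfy Definition~\ref{rigidified}~(1), and
that $\nabla$ is any connection along $X$, with curvature $\nabla^2$.
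Define $p$ and $b$ by (\ref{invariants}).
Then
\[
q = \tau\nabla\sigma, \qquad dp-q = (\nabla\tau)\sigma,
\]
which implies (E1).
In a local frame of $V$, we have $p_{IJ} = \tau_I\sigma_J$ with square matrices
$\tau_I$ and $\sigma_J$.
Hence $\sigma_J\adj(p_{IJ})\tau_I = \det(p_{IJ})$, and
\[
\Theta_{IJ}\,\tau = \det(p_{IJ})\nabla\tau .
\]
By the Leibniz rule, for a section $\tilde w$ of $V^{\otimes k}$ and
$f = \tau^{\otimes k}\tilde w$, we obtain
\begin{equation}\label{identities}
\begin{split}
\det(p_{IJ})\,dq - \Theta_{IJ} \wedge q
&= \det(p_{IJ})\,\tau(\nabla^2)\sigma, \\
\det(p_{IJ})\,df - \sum_a \Theta^{(a)}_{IJ}f
&= \det(p_{IJ})\,\tau^{\otimes k}\nabla\tilde w .
\end{split}
\end{equation}
It follows that a rigidified flat bundle gives a morphism to $Z$.

Now let a morphism $T \to Z^{\mathrm{an}}$ be given.
The minors of $p$ of size $r+1$ vanish, and some minor of size $r$ is invertible
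near each point.
Therefore the image $V$ of
\[
p: \cO(-mA)^{\oplus N} \to \cO(mA)^{\oplus N}
\]
is a subbundle of rank $r$.
This gives a factorization $p = \tau\sigma$, unique up to isomorphism, with the
properties (1) and (2) of Definition~\ref{rigidified}.

We work in a local frame of $V$.
By (E1), we can write $q = \tau q'$ and $dp-q = q''\sigma$.
Then
\[
q - \tau\,d\sigma = \tau(q'-d\sigma) = (d\tau - q'')\sigma .
\]
Since $\tau$ has a left inverse and $\sigma$ has a right inverse, this matrix
equals $\tau\alpha\sigma$ for a unique $r \times r$ matrix of $1$-forms
$\alpha$.
Thus $\nabla = d+\alpha$ is the unique local connection such that
$b = (\nabla\tau)\sigma - \tau\nabla\sigma$.
This condition does not depend on $e$ or on the frame, so the local connections
glue.

By (E2) and (\ref{identities}), $\nabla$ is flat.
The first part of (E3) says that $f_j = \tau^{\otimes k_j}\tilde w_j$ for a
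section $\tilde w_j$ of $V^{\otimes k_j}$, and the second part says that this
section is flat.
Its value at $o$ is $w_j$ by (E4).
Hence the monodromy takes values in $G$.
The two constructions are inverse to each other.
\end{proof}

\begin{Prop}\label{smooth}
The monodromy defines a smooth and surjective morphism of complex spaces
\[
\mu: Z^{\mathrm{an}} \to R(X,G)^{\mathrm{an}}.
\]
\end{Prop}

\begin{proof}
The morphism is the monodromy of the universal family of
Proposition~\ref{represents}.

Let $\rho \in R(X,G)$, and let $V$ be the associated flat bundle, framed at $o$.
By Theorem~\ref{generation}, $V(mA)$ and $V^*(mA)$ are globally generated.
A globally generated bundle of rank $r$ on $X$ is generated by $r+n$ general
sections.
We thus obtain $\sigma$ and $\tau$.
After composing $\sigma$ with an element of $GL_N$, its first $r$ components
give the prescribed frame at $o$.
This proves the surjectivity.

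For the smoothness, let $B' \to B$ be a small extension of Artinian local
$\C$-algebras.
Take a rigidified flat bundle $(V,\nabla,\sigma,\tau)$ over $B$ and a lifting
$\rho'$ of its monodromy to $G(B')$.
Then $\rho'$ defines a framed flat bundle $V'$ over $B'$ which lifts $V$.
Let $V_0$ be the restriction of $V$ to the closed point.
The obstructions to lifting the components of $\sigma$ and $\tau$ lie in
$H^1(X,V_0(mA))$ and $H^1(X,V_0^*(mA))$.
These groups vanish by Theorem~\ref{generation}.

Choose liftings $\sigma'$ and $\tau'$.
At $o$, the first $r$ components of $\sigma'$ differ from the frame of $V'$ by a
matrix in $GL_r(B')$ which reduces to the identity over $B$.
We correct them by the inverse of this matrix.
The result is a rigidified flat bundle over $B'$ with monodromy $\rho'$ which
lifts the given one.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

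\section{Counting the components}

We can now prove the main theorem.

\begin{Thm}\label{main}
For every reductive group $G$ and every $n$, there is a constant $C(n,G)$ such
that
\[
\log \nu(X,G) \le C(n,G)\,A^n
\]
for every smooth connected projective variety $X$ of dimension $n$ and every
admissible divisor $A$ on $X$.
For $G = GL_r$, we have
\[
\nu(X,GL_r) \le 2(r+1)^{cA^n}, \qquad
c = (n+1)(r+n)^2(2nr^3+3n+6)^n .
\]
\end{Thm}

\begin{proof}
Irreducible components and their multiplicities do not change when we pass to
the associated complex spaces.
By Proposition~\ref{smooth}, the inverse image of each irreducible component of
$R(X,G)$ contains an irreducible component of $Z$ with the same multiplicity.
Different components of $R(X,G)$ give different components of $Z$, because $\mu$
is open.
Hence, by Lemma~\ref{Bezout},
\[
\nu(X,G) \le \nu(Z) \le 2d^{\dim \mathbb{V}},
\]
where $d$ is given by (\ref{degree}).
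By Lemma~\ref{sections},
\[
\dim \mathbb{V} \le
\Big((n+1)N^2(2m+n+2)^n + \sum_{j=1}^l N^{k_j}(k_jm+1)^n\Big)A^n .
\]
The integers $d,m,N,k_j$ depend only on $n$ and $G$, and $A^n \ge 1$.
This gives the first assertion.
For the second, we take $l=0$.
\end{proof}

\begin{Cor}\label{volume}
There are constants $C'(n,G)$ and $C''(G)$ with the following properties.

(1) If $K_X$ is nef and big, then $\log \nu(X,G) \le C'(n,G)K_X^n$.

(2) If $X$ is any surface of general type, with topological Euler number $e(X)$,
then $\log \nu(X,G) \le C''(G)\,e(X)$.

(3) If $X$ has any dimension and has degree $\delta$ in a projective space, then
$\log \nu(X,G) \le C''(G)\,\delta^3$.
\end{Cor}

\begin{proof}
(1) We use Proposition~\ref{examples}~(2).

(2) The minimal model $X_0$ has the same fundamental group as $X$, and
$K_{X_0}^2 \le 3e(X_0) \le 3e(X)$ by \cite{Miyaoka}.

(3) By the Lefschetz hyperplane theorem, we may assume that $n \le 2$.
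Let $H$ be a hyperplane section, and take $A = K_X+(n+2)H$.
The genus $g$ of a curve section satisfies $2g-2 \le \delta(\delta-3)$, so that
\[
A \cdot H^{n-1} = 2g-2+3\delta \le \delta^2 .
\]
This suffices for $n=1$.
For $n=2$, the Hodge index theorem gives
$A^2 \le (A \cdot H)^2/\delta \le \delta^3$.
\end{proof}

The assumption in (2) cannot be dropped.
Two logarithmic transformations of the same order $k$ on a rational elliptic
surface give a surface with Euler number $12$ and fundamental group $\Z/k$.

A representation is called {\it rigid} if its conjugacy class is open in
$R(X,G)$.
We do not require cohomological rigidity.

\begin{Cor}
Assume that $K_X$ is nef and big.
Then there are at most $\exp(C'(n,G)K_X^n)$ conjugacy classes of rigid
representations $\pi_1(X) \to G$.
For $G = GL_r$ or $SL_r$, the same number bounds the degree over $\mathbb{Q}$ of
the field generated by the traces of a rigid representation.
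\end{Cor}

\begin{proof}
An open conjugacy class is dense in a union of irreducible components, and
distinct classes give distinct components.
The automorphisms of $\C$ permute the rigid classes.
Therefore the character of a rigid representation has at most $\nu(X,G)$
conjugates.
\end{proof}

The order of growth in Corollary~\ref{volume}~(1) is optimal.
The examples are surfaces isogenous to a product, of the type studied in
\cite{BC}.

\begin{Prop}\label{sharp}
For every $n \ge 2$, there are a constant $c_n>0$ and manifolds $X$ of dimension
$n$ with ample canonical bundle and arbitrarily large $K_X^n$ such that, for all
$r$, $R(X,GL_r)$ has at least $\exp(c_nK_X^n)$ connected components.
\end{Prop}

\begin{proof}
Let $\Delta = (\Z/2)^3$ with basis $e_1,e_2,e_3$, and let $k \ge 6$ be even.
Let $C_1$ be a $\Delta$-covering of $\mathbb{P}^1$ with $k$ branch points, whose
local monodromies are $e_1,e_2,e_3$, each repeated a positive even number of
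times.
Let $C_2$ be a $\Delta$-covering with six branch points, whose local monodromies
are $e_1+e_2$, $e_1+e_3$ and $e_1+e_2+e_3$, each repeated twice.
Both curves are connected, and $\Delta$ acts freely on $C_1 \times C_2$.
We have $\deg K_{C_1} = 4k-16$ and $\deg K_{C_2} = 8$.
Thus $S = (C_1 \times C_2)/\Delta$ has ample canonical bundle, with
$K_S^2 = 8(k-4)$ and $b_1(S) = 0$.

The group $\pi_1(S)$ surjects onto the orbifold fundamental group of
$C_1/\Delta$, whose abelianization is $(\Z/2)^{k-1}$.
Hence $R(S,GL_1)$ is a finite set with at least $2^{k-1}$ elements.

Let $X$ be the product of $S$ with $n-2$ curves of genus $2$.
Then $K_X^n = 2^{n-3}\,n!\,K_S^2$.
The determinant and the restriction to $\pi_1(S)$ give a continuous surjection
$R(X,GL_r) \to R(S,GL_1)$.
\end{proof}

Two questions are not answered here.
For $n \ge 3$, we do not know whether Corollary~\ref{volume}~(1) extends to
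varieties of general type without a smooth minimal model, with $K_X^n$ replaced
by the volume.
We also do not know whether $\pi_1(X)$ itself has a presentation of length
$O(A^n)$, which would imply Theorem~\ref{main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{Aubin}
T. Aubin,
{\it \'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes
compactes},
Bull. Sci. Math. {\bf 102} (1978), 63--95.

\bibitem{BC}
I. Bauer and F. Catanese,
{\it Some new surfaces with $p_g=q=0$},
The Fano Conference, Univ. Torino, 2004, 123--142.

\bibitem{Deligne-ED}
P. Deligne,
{\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers},
Lecture Notes in Math. {\bf 163}, Springer, 1970.

\bibitem{Deligne-Hodge}
P. Deligne,
{\it Hodge cycles on abelian varieties},
Lecture Notes in Math. {\bf 900}, Springer, 1982, 9--100.

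\bibitem{Demailly}
J.-P. Demailly,
{\it Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel
holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete},
Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982), 457--511.

\bibitem{Fulton}
W. Fulton,
{\it Intersection theory}, second edition, Springer, 1998.

\bibitem{GS}
P. Griffiths and W. Schmid,
{\it Locally homogeneous complex manifolds},
Acta Math. {\bf 123} (1969), 253--302.

\bibitem{Gu}
K. Gu,
{\it On the torsion subgroup of the N\'eron--Severi group},
arXiv:2610.34115.

\bibitem{JZ}
J. Jost and K. Zuo,
{\it Arakelov type inequalities for Hodge bundles over algebraic varieties, I},
J. Algebraic Geom. {\bf 11} (2002), 535--546.

\bibitem{Kollar-free}
J. Koll\'ar,
{\it Effective base point freeness},
Math. Ann. {\bf 296} (1993), 595--605.

\bibitem{Kollar-book}
J. Koll\'ar,
{\it Rational curves on algebraic varieties}, Springer, 1996.

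\bibitem{Kweon}
H. J. Kweon,
{\it Bounds on the torsion subgroups of N\'eron--Severi groups},
Trans. Amer. Math. Soc. {\bf 374} (2021), 351--365.

\bibitem{KV}
H. J. Kweon and M. Venkatesh,
{\it Bornes de torsion et un th\'eor\`eme effectif du pgcd},
arXiv:2511.00431.

\bibitem{LSZ}
G. Lan, M. Sheng and K. Zuo,
{\it Semistable Higgs bundles, periodic Higgs bundles and representations of
algebraic fundamental groups},
J. Eur. Math. Soc. {\bf 21} (2019), 3053--3112.

\bibitem{Langer}
A. Langer,
{\it Semistable modules over Lie algebroids in positive characteristic},
Doc. Math. {\bf 19} (2014), 509--540.

\bibitem{Miyaoka}
Y. Miyaoka,
{\it On the Chern numbers of surfaces of general type},
Invent. Math. {\bf 42} (1977), 225--237.

\bibitem{Simpson-Higgs}
C. Simpson,
{\it Higgs bundles and local systems},
Publ. Math. IH\'ES {\bf 75} (1992), 5--95.

\bibitem{Simpson-moduli}
C. Simpson,
{\it Moduli of representations of the fundamental group of a smooth projective
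variety I, II},
Publ. Math. IH\'ES {\bf 79} (1994), 47--129; {\bf 80} (1994), 5--79.

\bibitem{Simpson-iterated}
C. Simpson,
{\it Iterated destabilizing modifications for vector bundles with connection},
Contemp. Math. {\bf 522} (2010), 183--206.

\bibitem{Takayama}
S. Takayama,
{\it Local simple connectedness of resolutions of log-terminal singularities},
Internat. J. Math. {\bf 14} (2003), 825--836.

\bibitem{Yau}
S.-T. Yau,
{\it On the Ricci curvature of a compact K\"ahler manifold and the complex
Monge--Amp\`ere equation, I},
Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\bibitem{Yau-Schwarz}
S.-T. Yau,
{\it A general Schwarz lemma for K\"ahler manifolds},
Amer. J. Math. {\bf 100} (1978), 197--203.

\end{thebibliography}

\end{document}
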